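\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\A{\mathcal{A}}
\newcommand\Id{\textup{id}}
\newcommand\del{\partial}
\newcommand\Der{\textup{Der}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Question}[Theorem]{Question}\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title[Non-loose Legendrians in high dimensions]{The topology of non-loose Legendrian submanifolds in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in standard contact $\R^{2n+1}$ with $n\geq2$, and more generally in the contactisation of a Liouville manifold, every formal Legendrian embedding of a closed connected manifold is realised by infinitely many pairwise non-isotopic non-loose Legendrians. Using surgery, we show that only the bordism class of a formal Legendrian matters for the existence of a representative whose Chekanov--Eliashberg algebra has a representation of given dimension. We then find a two-dimensional representation in every bordism class.
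\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In contact manifolds of dimension $2n{+}1\geq5$, Murphy \cite{Mu} has singled out the class of \emph{loose} Legendrian submanifolds and proved that they satisfy an $h$-principle: each formal Legendrian isotopy class of a closed connected manifold contains exactly one loose Legendrian up to isotopy. The non-loose Legendrians are much less well understood. Ekholm, Etnyre and Sullivan \cite{EES1} found infinite families of spheres, tori and surfaces with equal classical invariants, and further examples have come from generating families \cite{BST} and from front spinning \cite{DRG}. Eliashberg, Ganatra and Lazarev \cite{EGL, La} showed that a formal class which bounds a formal Lagrangian contains a Legendrian with an exact filling, and hence a non-loose one. Recently Strako\v{s} \cite{St} used clasp moves to derive infinite families from suitable Legendrians which are already non-loose.

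Each of these constructions either concerns special formal classes or needs a non-loose Legendrian to start from. As far as we know, the following Legendrian counterpart of the existence problem for tight contact structures has remained open even in $\R^{2n+1}$.

\begin{Problem}[Non-loose Realisation Problem]\label{prob:main}
Which formal Legendrian isotopy classes contain a non-loose Legendrian?
\end{Problem}

The analogous question in $\R^3$ has a restrictive answer. For instance, every Legendrian unknot with $tb<-1$ is a stabilisation \cite{EF}.

We approach Problem \ref{prob:main} by the method which Bowden, Crowley and Stipsicz \cite{BCS}, building on Geiges \cite{Ge} and Kreck \cite{Kr}, developed for Stein fillability. They consider a geometric property which survives those handle attachments that an $h$-principle can supply. Since a bordism can be simplified until it has no other handles, it is enough to find one model with the property in the correct bordism class. The unstable information which bordism forgets is restored at the end by connected sums with spheres.

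Let $(P,\lambda)$ be a connected Liouville manifold of finite type and of dimension $2n\geq4$, and let
\[ (Y,\xi)=\bigl(P\times\R,\ \ker(dz+\lambda)\bigr) \]
be its contactisation. Examples are $\R^{2n+1}$ and the $1$-jet spaces of closed manifolds. A formal Legendrian embedding $f\colon\Lambda\to Y$ comes with an isomorphism $T\Lambda\otimes\C\cong f^*\xi$, and so defines a class
\[ [f]\in\Omega_n(Y;\xi) \]
in the Legendrian bordism group; see Definition \ref{def:xi}. The property we propagate is that the Chekanov--Eliashberg algebra, taken ungraded and over the field $\F$ with two elements, has an $r$-dimensional representation. Loose Legendrians never have this property.

\begin{Theorem}\label{thm:bordism}
For each $r\geq1$ there is a subgroup $\Omega^r_n(Y;\xi)\subset\Omega_n(Y;\xi)$ with the following property. A formal Legendrian embedding $f$ of a closed connected manifold is formally isotopic to a Legendrian with an $r$-dimensional representation if and only if $[f]\in\Omega_n^r(Y;\xi)$.
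\end{Theorem}

\noindent (See Theorem \ref{thm:surgery} for a fuller statement.) We shall show that $\Omega^2_n(Y;\xi)$ is the whole bordism group. This solves Problem \ref{prob:main} in $Y$, in a strong form.

\begin{Theorem}\label{thm:main}
Every formal Legendrian embedding of a closed connected manifold in $(Y,\xi)$ is formally isotopic to infinitely many pairwise non-isotopic non-loose Legendrian embeddings, each of which has a two-dimensional representation. The first assertion also holds in the standard contact sphere $S^{2n+1}$, $n\geq2$.
\end{Theorem}

\noindent In particular, the formal invariants never determine a Legendrian in these contact manifolds. Problem \ref{prob:main} in an arbitrary contact manifold is not settled here; see Problem \ref{prob:closed}.

\begin{Corollary}\label{cor:which}
A closed connected manifold $\Lambda$ of dimension $n\geq2$ has a non-loose Legendrian embedding in $\R^{2n+1}$ if and only if $T\Lambda\otimes\C$ is trivial.
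\end{Corollary}

The model which we use in a given bordism class is very simple: it consists of three parallel copies of an arbitrary Legendrian in that class, which may well be loose. The bordism group has exponent two, so the three copies represent the original class. Any two of the copies bound an exact Lagrangian. Each copy belongs to two of the three pairs, and for this reason the three resulting augmentations combine to form a two-dimensional representation. Representations of dimension two were first used for Legendrian knots by Sivek \cite{Si}, and were related to satellites by Ng and Rutherford \cite{NR}.

In Section \ref{sec:surgery} we set up Legendrian bordism and prove the surgery lemmas, which are valid in any contact manifold of dimension at least five. In Section \ref{sec:homology} we follow representations through these surgeries and prove Theorem \ref{thm:bordism}. Section \ref{sec:copies} treats parallel copies and proves Theorem \ref{thm:main}. Section \ref{sec:further} contains examples and open problems.

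\section{Legendrian bordism and ambient surgery}\label{sec:surgery}

In this section $(N,\xi=\ker\alpha)$ is a connected contact manifold of dimension $2n{+}1\geq5$, and $\xi$ carries a complex structure compatible with $d\alpha$. A \emph{link} is a closed Legendrian submanifold, which need not be connected.

Given a link $\Gamma$ and a connected Legendrian $f$ in the same bordism class, we wish to pass from $\Gamma$ to the formal class of $f$ by operations which preserve representations. We do this in two stages. First we realise the handles of a bordism by ambient surgeries, which brings us to the regular homotopy class of $f$. Then we cancel the double points of a regular homotopy by connected sums with small unknots.

\subsection{The surgery setting}\label{subsec:setting}
A \emph{formal Legendrian embedding} of an $n$-manifold $\Lambda$ is a smooth embedding $g\colon\Lambda\to N$ together with a homotopy of monomorphisms $G_s\colon T\Lambda\to g^*TN$, such that $G_0=dg$ and the image of $G_1$ is Lagrangian in $\xi$. A path of formal Legendrian embeddings is a \emph{formal isotopy}. Since $n\geq2$, every formal Legendrian embedding of a closed manifold is formally isotopic to a genuine one \cite{Mu}, \cite[Chapter 7]{CE}. We therefore work with genuine embeddings throughout.

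\begin{Definition}[$\xi$-structures and Legendrian bordism]\label{def:xi}
A $\xi$-structure on a compact manifold $M$ is a map $g\colon M\to N$ together with an isomorphism of complex vector bundles
\[ TM\otimes\C\cong g^*\xi\ \text{ if }\dim M=n,\qquad TM\otimes\C\cong g^*\xi\oplus\C\ \text{ if }\dim M=n{+}1. \]
The bordism group of closed $n$-manifolds with $\xi$-structure is denoted by $\Omega_n(N;\xi)$.
\end{Definition}

This is the unoriented version of the groups studied by Arnold and Audin \cite{Ar,Au}. Because
\begin{equation}\label{eq:stable}
\pi_i\bigl(U(n{+}1),U(n)\bigr)=0\quad\text{for } i\leq 2n,
\end{equation}
a $\xi$-structure on an $(n{+}1)$-manifold induces one on the boundary, unique up to homotopy. It does not matter whether the inward or the outward normal is used, as $-1$ and $1$ are joined by a path in $\C^*$. Hence $M\times[0,1]$ is a nullbordism of $M\sqcup M$, and
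\begin{equation}\label{eq:two}
2\cdot\Omega_n(N;\xi)=0.
\end{equation}

A Legendrian immersion has a $\xi$-structure, given by the complexification of its differential. Formally isotopic embeddings have homotopic $\xi$-structures. In the other direction we have Gromov's $h$-principle; see \cite{EMi} or \cite[Chapter 7]{CE}.

\begin{Theorem}[Gromov]\label{thm:gromov}
\begin{enumerate}
\item Two Legendrian immersions with homotopic $\xi$-structures are joined by a Legendrian regular homotopy.
\item Let $M$ be compact of dimension at most $n$. A monomorphism $TM\to\xi$ with isotropic image, which near $\del M$ is the differential of an isotropic immersion, is homotopic through such monomorphisms, rel a neighbourhood of $\del M$, to the differential of an isotropic immersion.
\end{enumerate}
\end{Theorem}

An \emph{exact Lagrangian cobordism} from a link $\Gamma_-$ to a link $\Gamma_+$ is a submanifold $V^{n+1}\subset\R\times N$ which is cylindrical over $\Gamma_\pm$ near $t=\pm\infty$, is otherwise compact, and satisfies $e^t\alpha|_V=dh$. Here $h$ is required to take a single constant value on each of the two ends, even when they are disconnected. Such cobordisms can be concatenated. If $\Gamma_-$ is empty, $V$ is an \emph{exact filling}. Since $T(\R\times N)=\xi\oplus\C$, the compact part of $V$ has a $\xi$-structure extending those of $\Gamma_\pm$.

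\subsection{Ambient surgery}\label{subsec:ambient}
Let $\Gamma$ be a link and $\phi\colon S^k\times D^{n-k}\to\Gamma$ an embedding, with $0\leq k\leq n{-}1$. Write $y_0,\dots,y_{n-k-1}$ for the coordinates on $D^{n-k}$, and identify a neighbourhood of $\Gamma$ with a neighbourhood of the zero section of $J^1\Gamma$. The covectors $s\,dy_0$ over $\phi(S^k\times0)$, for small $s\geq0$ and with $z=0$, form an isotropic \emph{collar}. The vectors $\del_{y_1},\dots,\del_{y_{n-k-1}}$ give a Lagrangian frame of its symplectic normal bundle.

\begin{Definition}[Surgery disc]
A surgery disc for $\phi$ is an isotropic embedding $u\colon D^{k+1}\to N$ with a Lagrangian frame $\nu$ of its symplectic normal bundle, such that $(u,\nu)$ agrees with the framed collar near the boundary and the interior of the disc misses $\Gamma$.
\end{Definition}

\begin{Theorem}[{Dimitroglou Rizell \cite[Section 4]{DR1}}]\label{thm:ambient}
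A surgery disc $(u,\nu)$ for $\phi$ gives rise to an exact Lagrangian cobordism $V$ from $\Gamma$ to a link $\Gamma'$, which is diffeomorphic rel $\Gamma$ to the trace of the surgery on $\phi$. Outside a neighbourhood of the disc, $V$ is the cylinder over $\Gamma$. Inside, it is the image of a fixed model under a contact embedding of a contractible neighbourhood in $J^1\R^n$ which takes a standard framed disc to $(u,\nu)$. The neighbourhood can be shrunk at will, and this changes the model by an isotopy.
\end{Theorem}

We say that $\Gamma'$ is obtained by an \emph{ambient $k$-surgery}. In the model the front changes like $z^2=(|x|^2-|y|^2+c)^3$, where $x\in\R^{k+1}$ and $y\in\R^{n-k-1}$, as $c$ increases through zero. For $k=0$ this is the familiar connected sum along cusp edges.

By an \emph{unknot} we mean a Legendrian sphere isotopic to the one with front $z^2=(1-|x|^2)^3$, scaled to fit into a Darboux chart. It has an exact filling by a disc.

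Near any of its points, a Legendrian $f(\Lambda)$ looks like a piece of cusp edge in a suitable chart. Place a small unknot $U$ opposite this edge and join the two by a $0$-surgery. The new front has two sheets over a half-space with a bump, and retracting the bump is a Legendrian isotopy back to $f(\Lambda)$. We call this the \emph{trivial sum} $f(\Lambda)\sharp U$.

\subsection{Regular homotopy and formal isotopy}\label{subsec:unstable}
Let $\Lambda$ be a closed connected $n$-manifold. For a map $f\colon\Lambda\to N$, consider quadruples $(x,y,\beta,o)$, where $x,y\in\Lambda$, $\beta$ is a path in $N$ from $f(x)$ to $f(y)$, and $o$ is an orientation of $T_x\Lambda\oplus T_y\Lambda$. A \emph{type} is a path component of the space of these quadruples, and reversing $o$ gives the \emph{opposite} type. A homotopy of $f$ identifies the types of all its stages.

The track of a generic smooth regular homotopy $f_t$ between two embeddings has finitely many double points $f_t(x)=f_t(y)$, all transverse. Once $x$ and $y$ are ordered, each double point has a type: $\beta$ is constant, and $o$ is the orientation for which $T_x\Lambda$, $T_y\Lambda$ and $\dot f_t(x)-\dot f_t(y)$ together give the orientation of $N$. We need the following one-parameter Whitney trick. Its dimension hypothesis, $2\dim N>3n+3$, holds because $n\geq2$.

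\begin{Theorem}[{Dax \cite{Dax}, Hatcher--Quinn \cite{HQ}}]\label{thm:dax}
If the double points of a generic regular homotopy between embeddings $\Lambda^n\to N^{2n+1}$ can be grouped in pairs of opposite type, then the regular homotopy is homotopic rel its ends, through regular homotopies, to an isotopy.
\end{Theorem}

For simply connected $N$, the next lemma appears in \cite{EMu}.

\begin{Lemma}\label{lem:formal}
Let $f_t$ be a Legendrian regular homotopy between embeddings. If the double points of a generic smooth perturbation of $f_t$ can be grouped in pairs of opposite type, then $f_0$ and $f_1$ are formally isotopic.
\end{Lemma}

\begin{proof}
Theorem \ref{thm:dax} gives immersions $g_{s,t}$, independent of $s$ when $t=0,1$, such that $g_{1,t}=f_t$ and each $g_{0,t}$ is an embedding. Choose a connection on $TN=\xi\oplus\R$ which preserves the splitting and is unitary on $\xi$. Parallel transport in the $s$-direction turns $dg_{s,t}$ into monomorphisms $G_{s,t}$ covering $g_{0,t}$. The pairs $(g_{0,t},G_{s,t})$ form the required formal isotopy.
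\end{proof}

We next produce double points of prescribed type. Put $b_0(x)=\frac12(1-|x|^2)^{3/2}$ on the unit ball of $\R^n$. Extend it to a family $b_t$, $t\in[0,1]$, of functions which equal $b_0$ near $|x|=1$ and whose only interior critical point is a non-degenerate maximum at $0$, with $b_t(0)=\frac12+\frac32t$. Let $U_t\subset J^1\R^n$ be the unknot whose front has the two sheets
\[ z=1+b_0(x)\qquad\text{and}\qquad z=1-b_t(x). \]
Then $U_0$ lies in $\{z>0\}$, and the isotopy $U_t$ crosses the zero section exactly once, transversally, at $t=\frac13$. After scaling, this model fits into any chart around a point of a Legendrian in which the Legendrian is the zero section. We call $U_1$ a \emph{meridian} at that point.

\begin{Lemma}[Clasp Lemma]\label{lem:clasp}
Let $f\colon\Lambda\to N$ be a Legendrian embedding, $\theta$ a type and $y\in\Lambda$. There is an ambient $0$-surgery joining $f(\Lambda)$ to a meridian at $f(y)$ whose result is the image of a Legendrian embedding $f^\theta\colon\Lambda\to N$, such that $f$ is joined to $f^\theta$ by a Legendrian regular homotopy with a single double point, of type $\theta$.
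\end{Lemma}

\begin{proof}
As $\Lambda$ is connected, we can represent $\theta$ by $(x,y,\beta,o)$ with $x\neq y$ and with the interior of $\beta$ disjoint from $f(\Lambda)$. Isotope $f$ to a trivial sum $f(\Lambda)\sharp U$ at $f(x)$, along an arc $a$ which ends on the cusp edge of $U$.

In the complement of $f(\Lambda)$ we now shrink $U$, carry it along $\beta$, and expand it onto the sphere $U_0$ of the model at $f(y)$. The reflection $(x_1,p_1)\mapsto(-x_1,-p_1)$ of $J^1\R^n$ preserves $U_0$, reverses its orientation, and is induced by an element of the connected group $U(n)$. So we can make $U$ arrive with either orientation. Extend this isotopy to a contact isotopy supported in the complement of $f(\Lambda)$, and apply the extension to $a$ and to $f(\Lambda)\sharp U$. We obtain a Legendrian isotopy from $f$ to a sum $f(\Lambda)\sharp U_0$ along a new arc $a'$.

The moving part of $U_t$ sweeps out a set of dimension $n{+}1$. Since $n{+}2<2n{+}1$, after a perturbation $a'$ misses this set. We make the neck of the sum so thin that it does too. Then $f(\Lambda)\sharp U_t$ is a Legendrian regular homotopy with one double point, and we let $f^\theta$ be its end. The double point involves $y$ and a point close to $x$ which has travelled along $\beta$. Its type is therefore $(x,y,\beta,\pm o)$, and the two choices of orientation for $U$ give the two signs.
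\end{proof}

We call the passage from $f$ to $f^\theta$ a \emph{clasp move}.

\subsection{The surgery lemmas}\label{subsec:lemmas}
The first lemma says that the $\xi$-structure is the only obstruction to realising a handle. Related existence results for Lagrangians are proved in \cite{EGL,La}; we need only control the $\xi$-structure, which allows a short argument.

\begin{Lemma}[Handle Lemma]\label{lem:handle}
Let $L$ be the trace of the surgery on $\phi\colon S^k\times D^{n-k}\to\Gamma$, where $0\leq k\leq n{-}1$, and let $L$ carry a $\xi$-structure extending that of the link $\Gamma$. Then there is a surgery disc for $\phi$ whose cobordism $V\cong L$ induces this $\xi$-structure, up to homotopy rel $\Gamma$.
\end{Lemma}

\begin{proof}
Let $D\cong D^{k+1}$ be the core of the handle, extended down to $\Gamma$, and trivialise $TL$ over $D$. As $L$ deformation retracts to $\Gamma\cup D$, an extension of the $\xi$-structure of $\Gamma$ is determined up to homotopy by its restriction to $D$. This is a pair
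\[ g\colon D\to N,\qquad G\colon\C^{n+1}\cong g^*\xi\oplus\C, \]
which is prescribed on $\del D$.

We first compute this pair for the cobordism of a surgery disc $(u,\nu)$. Complexifying $du$ and $\nu$ gives a trivialisation $\tau\colon\C^n\cong u^*\xi$. In the model of Theorem \ref{thm:ambient}, with the standard trivialisation of the contact distribution, the $\xi$-structure on the core is a map $\gamma\colon D\to GL_{n+1}(\C)$, which does not depend on $(u,\nu)$. The model is contractible, and its embedding takes the standard disc and trivialisation to $u$ and $\tau$. Hence the pair of $V$ is homotopic rel $\del D$ to
\begin{equation}\label{eq:model}
\bigl(u,\ (\tau\oplus\Id)\circ\gamma\bigr).
\end{equation}
The restriction $\tau_\del$ of $\tau$ to $\del D$ is determined by the collar, and the prescribed value of $G$ on $\del D$ is $(\tau_\del\oplus\Id)\circ\gamma$. This last statement concerns only a neighbourhood of $\phi(S^k\times0)$, so it holds whether or not a surgery disc exists.

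Now let $(g,G)$ come from the given $\xi$-structure. The isomorphism $G\circ\gamma^{-1}$ equals $\tau_\del\oplus\Id$ on $\del D$. By \eqref{eq:stable} it is homotopic rel $\del D$ to $\tau'\oplus\Id$ for some $\tau'\colon\C^n\cong g^*\xi$. The space of Lagrangian frames of $\C^n$ is homotopy equivalent to the space of complex frames. So, after a further homotopy, $\tau'(\R^n)$ is Lagrangian and $(g,\tau')$ agrees with the framed collar near $\del D$.

Apply Theorem \ref{thm:gromov}(2) to the restriction of $\tau'$ to $TD$, and lift the resulting homotopy to the remaining $n{-}k{-}1$ vectors of the frame. We obtain a framed isotropic immersion $(u,\nu)$ with $(u,\tau)$ homotopic to $(g,\tau')$ rel $\del D$. Both $2(k{+}1)$ and $(k{+}1)+n$ are less than $2n{+}1$. Hence a generic isotropic perturbation of $u$, fixed near $\del D$, is embedded and has interior disjoint from $\Gamma$. This is a surgery disc, and by \eqref{eq:model} it induces the given $\xi$-structure.
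\end{proof}

\begin{Lemma}[Stable Surgery Lemma]\label{lem:stable}
Let $\Gamma\subset N$ be a non-empty link and $f\colon\Lambda\to N$ a Legendrian embedding of a closed connected manifold, with $[\Gamma]=[f]\in\Omega_n(N;\xi)$. Then there is an exact Lagrangian cobordism from $\Gamma$ to the image of a Legendrian embedding $f'\colon\Lambda\to N$ which is Legendrian regularly homotopic to $f$.
\end{Lemma}

\begin{proof}
Let $L$ be a bordism from $\Gamma$ to $\Lambda$. Since $N$ and $GL_{n+1}(\C)$ are connected, $\xi$-structures extend over the trace of any $0$-surgery. We may therefore take interior connected sums and assume that $L$ is connected. Both ends of $L$ are non-empty, so $L$ has a handle decomposition relative to $\Gamma$ with handles of index $1,\dots,n$ only.

We realise these handles one after another by Lemma \ref{lem:handle}. After each step, the $\xi$-structure on the next level of $L$ is homotopic to that of the new link, and we extend this homotopy over the rest of $L$. The concatenation of the cobordisms ends at a Legendrian embedding $f'$ of $\Lambda$ whose $\xi$-structure is homotopic to that of $f$. Now apply Theorem \ref{thm:gromov}(1).
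\end{proof}

\begin{Lemma}[Unstable Surgery Lemma]\label{lem:unstable}
Let $f,f'\colon\Lambda\to N$ be Legendrian embeddings of a closed connected manifold which are Legendrian regularly homotopic. Then finitely many clasp moves turn $f'$ into an embedding formally isotopic to $f$.
\end{Lemma}

\begin{proof}
Take a Legendrian regular homotopy from $f$ to $f'$, and let $\theta_1,\dots,\theta_m$ be the types of the double points of a generic perturbation. Starting from $f'$, perform clasp moves of the opposite types. The concatenated regular homotopy satisfies the hypothesis of Lemma \ref{lem:formal}.
\end{proof}

\section{Contact homology and Legendrian bordism}\label{sec:homology}

From now on $Y=P\times\R$ is as in the introduction, and $N\subset Y$ is a connected open set. All contact homology is computed in $Y$. After recalling the facts we need, we explain how to build representations of a link from those of its sublinks, and then prove the Surgery Theorem.

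\subsection{Representations}\label{subsec:reps}
For a generic link $\Gamma\subset Y$, the Chekanov--Eliashberg algebra $\A(\Gamma)$ is the free unital $\F$-algebra on the finitely many Reeb chords of $\Gamma$. Its differential $\del$ counts rigid holomorphic discs with one positive puncture. We set all homology coefficients equal to $1$ and ignore the grading. We use no idempotents, even when $\Gamma$ is disconnected.

\begin{Theorem}\label{thm:facts}
\begin{enumerate}
\item \cite{EES2} The stable tame isomorphism class of $(\A(\Gamma),\del)$ is an invariant of the Legendrian isotopy class of $\Gamma$.
\item \cite{Ek,EHK,DR2} An exact Lagrangian cobordism from $\Gamma_-$ to $\Gamma_+$ induces a unital morphism of differential algebras $\Phi\colon\A(\Gamma_+)\to\A(\Gamma_-)$. Here $\A(\emptyset)=\F$.
\item \cite[Theorem 1.1]{DR1} For a sufficiently thin ambient $k$-surgery along a generic disc, with $k<n{-}1$, the morphism $\Phi$ is surjective and $\Gamma_+$ has exactly one more Reeb chord than $\Gamma_-$.
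\item \cite[Section 8]{Mu}, \cite{EES1} If $\Gamma$ is connected and loose, then $1\in\del\A(\Gamma)$.
\end{enumerate}
\end{Theorem}

An \emph{$r$-dimensional representation} of $\Gamma$ is a unital algebra homomorphism $\rho\colon\A(\Gamma)\to M_r(\F)$ with $\rho\circ\del=0$. For $r=1$ it is called an \emph{augmentation}. By Theorem \ref{thm:facts}(4), a connected Legendrian with a representation is non-loose. By Theorem \ref{thm:facts}(2), a link with an exact filling has an augmentation.

To tell Legendrians apart we use Chekanov's linearisation \cite{Ch}, with matrix coefficients as in \cite{DRG}. Let $\Der(\rho)$ be the space of linear maps $D\colon\A(\Gamma)\to M_r(\F)$ with
\[ D(ab)=D(a)\rho(b)+\rho(a)D(b). \]
Such a map is freely determined by its values on the Reeb chords, so the dimension of $\Der(\rho)$ is $r^2$ times their number. The formula $\delta D=D\circ\del$ defines a differential on $\Der(\rho)$, and we write $H(\rho)=\ker\delta/\operatorname{im}\delta$.

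\begin{Definition}
Let $h_r(\Gamma)$ be the maximum of $\dim H(\rho)$ over the finitely many $r$-dimensional representations $\rho$ of $\Gamma$. If there are none, put $h_r(\Gamma)=-\infty$.
\end{Definition}

\begin{Lemma}\label{lem:h}
\begin{enumerate}
\item The number $h_r$ is a Legendrian isotopy invariant.
\item If there is an exact Lagrangian cobordism from $\Gamma_-$ to $\Gamma_+$ and $\Gamma_-$ has an $r$-dimensional representation, then so does $\Gamma_+$.
\item If $\Gamma_+$ is obtained from $\Gamma_-$ by an ambient $0$-surgery, then $h_r(\Gamma_+)\geq h_r(\Gamma_-)-r^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Isomorphisms clearly preserve $h_r$. A stabilisation adds generators $a,b$ with $\del a=b$. Representations extend over it and restrict from it, and $\Der(\rho)$ changes by an acyclic summand.

(2) Compose the representation with $\Phi$.

(3) Since $0<n{-}1$, Theorem \ref{thm:facts}(3) applies after an isotopy. As $\Phi$ is surjective, $D\mapsto D\circ\Phi$ is an injective chain map $\Der(\rho)\to\Der(\rho\circ\Phi)$. Its cokernel has dimension $r^2$, and the claim follows from the exact triangle in homology.
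\end{proof}

\subsection{Links and their sublinks}\label{subsec:links}
Let $\Gamma=\Gamma_1\sqcup\dots\sqcup\Gamma_m$, where each $\Gamma_i$ is a union of components. Call a Reeb chord from $\Gamma_j$ to $\Gamma_i$ an \emph{$(i,j)$-chord}. Following the boundary of a holomorphic disc gives Mishachev's link grading \cite{Mi}: if $c$ is an $(i,j)$-chord, then every word $c_1\cdots c_l$ in $\del c$ is \emph{composable}. This means that $c_\mu$ is an $(i_{\mu-1},i_\mu)$-chord, with $i_0=i$ and $i_l=j$. In particular the empty word occurs only if $i=j$.

For $I\subset\{1,\dots,m\}$ put $\Gamma_I=\bigsqcup_{i\in I}\Gamma_i$. The discs for which every $i_\mu$ lies in $I$ are exactly the discs with boundary on $\Gamma_I$. They therefore define the differential $\del_I$ of $\A(\Gamma_I)$.

\begin{Lemma}[Sublink Lemma]\label{lem:sublink}
Let $I_1,\dots,I_s$ be subsets of $\{1,\dots,m\}$, and suppose that $\Gamma_{I_a}$ has an $r_a$-dimensional representation $\rho_a$. If
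\[ \sum_{a\,:\,i\in I_a}r_a=r\qquad\text{for every } i, \]
then $\Gamma$ has an $r$-dimensional representation.
\end{Lemma}

\begin{proof}
Put $E_i=\bigoplus_{a\,:\,i\in I_a}\F^{r_a}$. For an $(i,j)$-chord $c$, define a linear map $\sigma(c)\colon E_j\to E_i$ as follows. If $i$ and $j$ both lie in $I_a$, then $\sigma(c)$ maps the summand $a$ of $E_j$ to the summand $a$ of $E_i$ by $\rho_a(c)$. On all other summands it is zero.

Extend $\sigma$ to composable words by composition, sending the empty word to the identity. The image of a word is again block diagonal. Its block $a$ is the value of $\rho_a$ on the word if all the $i_\mu$ lie in $I_a$, and is zero otherwise. Thus the block $a$ of $\sigma(\del c)$ is $\rho_a(\del_{I_a}c)=0$, and so $\sigma(\del c)=0$.

By hypothesis there are isomorphisms $T_i\colon E_i\to\F^r$. Define an algebra homomorphism $\rho$ by setting $\rho(c)=T_i\,\sigma(c)\,T_j^{-1}$ for each $(i,j)$-chord $c$. In a composable word the intermediate factors $T_{i_\mu}$ cancel, so $\rho(\del c)=T_i\,\sigma(\del c)\,T_j^{-1}=0$.
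\end{proof}

The simplest case is that in which each $\Gamma_i$ has an $r$-dimensional representation $\rho_i$. Then $\rho$ equals $\rho_i$ on the $(i,i)$-chords and vanishes on all other chords. A composable word contributes to $\delta$ only if $\rho$ is non-zero on all but at most one of its letters, so there is a splitting of complexes
\begin{equation}\label{eq:split}
\Der(\rho)=\bigoplus_{i,j}C_{ij},
\end{equation}
where $C_{ij}$ consists of the derivations vanishing on all chords other than the $(i,j)$-chords. Here $C_{ii}=\Der(\rho_i)$.

Suppose moreover that $\rho_i$ and $\rho_j$ are augmentations times the identity matrix. Then $C_{ij}$ is the tensor product of $M_r(\F)$ with a complex whose dimension is the number of $(i,j)$-chords. A complex of odd dimension has non-zero homology, and therefore
\begin{equation}\label{eq:odd}
\dim H(C_{ij})\geq r^2\quad\text{if the number of $(i,j)$-chords is odd.}
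\end{equation}
The parity of this number is unchanged by Legendrian isotopies of the link, since in a generic isotopy the $(i,j)$-chords appear and disappear in pairs.

The second part of the next lemma uses a Hopf link to create homology, as is done for generating families in \cite{BST}.

\begin{Lemma}\label{lem:growth}
Let $f\colon\Lambda\to N$ be a Legendrian embedding of a closed connected manifold, with an $r$-dimensional representation.
\begin{enumerate}
\item Every clasp move satisfies $h_r(f^\theta)\geq h_r(f)$.
\item There is a Legendrian embedding $f^+$, Legendrian regularly homotopic to $f$ in $N$, with $h_r(f^+)\geq h_r(f)+2r^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose a representation of $f(\Lambda)$ which realises $h_r(f)$. On each unknot we use an augmentation times the identity. An unknot is isotopic to a sphere with a single Reeb chord, so it has an odd number of chords.

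(1) Let $U$ be the meridian. By \eqref{eq:split} and \eqref{eq:odd}, we have $h_r(f(\Lambda)\sqcup U)\geq h_r(f)+r^2$. Now apply Lemma \ref{lem:h}(3).

(2) Isotope $f$ to a trivial sum $f(\Lambda)\sharp U$, and perform a clasp move using a meridian $U'$ at a point of $U$ away from the neck. The result $f^+$ is Legendrian regularly homotopic to $f$. It is obtained from the link $f(\Lambda)\sqcup U\sqcup U'$ by two ambient $0$-surgeries.

Before it crosses $U$, the sphere $U'$ can be shrunk and moved in the complement of $U$ until the two projections to $P$ are disjoint. There are then no chords between $U$ and $U'$. At the crossing, a single chord shrinks to a point and reappears with its direction reversed. So in the link $U\sqcup U'$ there is an odd number of chords in each of the two directions. Thus \eqref{eq:odd} applies to four summands of \eqref{eq:split}, and
\[ h_r\bigl(f(\Lambda)\sqcup U\sqcup U'\bigr)\geq h_r(f)+4r^2. \]
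Two applications of Lemma \ref{lem:h}(3) complete the proof.
\end{proof}

\subsection{The Surgery Theorem}\label{subsec:theorem}
Let
\[ \Omega^r_n(N;\xi)\subset\Omega_n(N;\xi) \]
be the set of classes of links in $N$ which have an $r$-dimensional representation. We emphasise that these links may be disconnected. The set contains $0$, the class of an unknot. Two links can be made disjoint by a small isotopy, so by Lemma \ref{lem:sublink} it is closed under addition. By \eqref{eq:two} it is a subgroup.

The following is the Legendrian counterpart of the surgery results of \cite[Section 3.2]{BCS}. For $N=Y$ it contains Theorem \ref{thm:bordism}.

\begin{Theorem}[Surgery Theorem]\label{thm:surgery}
Let $N\subset Y$ be a connected open set, let $f\colon\Lambda\to N$ be a Legendrian embedding of a closed connected manifold, and let $r\geq1$. The following are equivalent:
\begin{enumerate}
\item $f$ is formally isotopic in $N$ to a Legendrian embedding with an $r$-dimensional representation;
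\item $[f]\in\Omega^r_n(N;\xi)$;
\item $f$ is formally isotopic in $N$ to Legendrian embeddings with arbitrarily large $h_r$.
\end{enumerate}
\end{Theorem}

\begin{proof}
The implications $(3)\Rightarrow(1)\Rightarrow(2)$ are immediate.

$(2)\Rightarrow(3)$: Let $\Gamma\subset N$ be a link with an $r$-dimensional representation and $[\Gamma]=[f]$. If $\Gamma$ is empty, replace it by an unknot. Lemma \ref{lem:stable} gives an exact Lagrangian cobordism in $\R\times N\subset\R\times Y$ from $\Gamma$ to an embedding $f'$ which is Legendrian regularly homotopic to $f$ in $N$. By Lemma \ref{lem:h}(2), we have $h_r(f')\geq0$.

Applying Lemma \ref{lem:growth}(2) $k$ times, we obtain $f'_k$ in the same regular homotopy class with $h_r(f'_k)\geq2kr^2$. By Lemma \ref{lem:unstable}, clasp moves turn $f'_k$ into an embedding $f_k$ which is formally isotopic to $f$ in $N$. Finally $h_r(f_k)\geq2kr^2$ by Lemma \ref{lem:growth}(1).
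\end{proof}

\begin{Corollary}\label{cor:null}
If $[f]=0\in\Omega_n(Y;\xi)$, then the formal class of $f$ contains infinitely many pairwise non-isotopic Legendrians with augmentations. \qed
\end{Corollary}

\section{Parallel copies}\label{sec:copies}

It remains to find a link with a representation in every bordism class. Let $f\colon\Lambda\to Y$ be any Legendrian embedding of a closed manifold, and write $f_s$ for its translate by $s$ in the $z$-direction. Let $\ell>0$ be a lower bound for the lengths of the Reeb chords of $f$, so that the Legendrians $f_s(\Lambda)$, $0\leq s<\ell$, are disjoint. The following lemma is well known; we include the proof to check our convention on exactness.

\begin{Lemma}\label{lem:twocopy}
If $0<2d<\ell$, then the link $f_0(\Lambda)\sqcup f_d(\Lambda)$ has an exact filling, and hence an augmentation.
\end{Lemma}

\begin{proof}
Consider the embedded curve in the $(t,s)$-plane which runs along straight segments through
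\[ (+\infty,0),\quad(0,0),\quad(0,2d),\quad(\log2,2d),\quad(\log2,d),\quad(+\infty,d). \]
The integral of $e^t\,ds$ along it is $2d-2d=0$. Round the corners, and move the second vertical segment slightly so that the integral is still zero. We obtain a smooth embedded curve $(t(v),s(v))$, $v\in\R$, with $0\leq s(v)<\ell$. The map
\[ \Lambda\times\R\to\R\times Y,\qquad(x,v)\mapsto\bigl(t(v),f_{s(v)}(x)\bigr) \]
is then an embedding, and it pulls $e^t(dz+\lambda)$ back to $e^{t(v)}s'(v)\,dv$. This form has a primitive which vanishes on both cylindrical ends.
\end{proof}

\begin{Proposition}\label{prop:threecopy}
If $0<4\varepsilon<\ell$, then the link
\[ \Gamma=f_0(\Lambda)\sqcup f_\varepsilon(\Lambda)\sqcup f_{2\varepsilon}(\Lambda) \]
has a two-dimensional representation.
\end{Proposition}

\begin{proof}
Perturb $\Gamma$ to a generic link $\Gamma_1\sqcup\Gamma_2\sqcup\Gamma_3$. Each of the sublinks $\Gamma_{\{1,2\}}$, $\Gamma_{\{2,3\}}$ and $\Gamma_{\{1,3\}}$ is Legendrian isotopic to a link as in Lemma \ref{lem:twocopy}, with $d=\varepsilon$ or $d=2\varepsilon$. By Lemma \ref{lem:h}(1), each has an augmentation. Every index lies in exactly two of the three subsets, so Lemma \ref{lem:sublink} applies with $r_a=1$ and $r=2$.
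\end{proof}

\begin{Remark}
Nothing is assumed about $f$ here. If $f$ is loose, then no single copy has a representation, although the link does. The point of using three copies is that the number is odd, so that the bordism class is unchanged, while the copies can still be covered evenly by pairs.
\end{Remark}

We can now prove Theorem \ref{thm:main}, in a form which also localises the new Legendrians.

\begin{Theorem}\label{thm:local}
Let $f\colon\Lambda\to Y$ be a Legendrian embedding of a closed connected manifold, and let $N$ be any connected open neighbourhood of $f(\Lambda)$. Then $[f]\in\Omega^2_n(N;\xi)$, and $f$ is formally isotopic in $N$ to Legendrian embeddings with arbitrarily large $h_2$.
\end{Theorem}

\begin{proof}
For small $\varepsilon$, the link $\Gamma$ of Proposition \ref{prop:threecopy} lies in $N$, and each of its components is isotopic to $f$ in $N$. By \eqref{eq:two},
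\[ [f]=3[f]=[\Gamma]\in\Omega^2_n(N;\xi). \]
Now apply Theorem \ref{thm:surgery}.
\end{proof}

Every element of $\Omega_n(Y;\xi)$ is represented by a link, by Theorem \ref{thm:gromov}(2) and general position. Applying Theorem \ref{thm:local} to its components shows that $\Omega^2_n(Y;\xi)=\Omega_n(Y;\xi)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Represent the formal class by a Legendrian embedding $f$. Theorem \ref{thm:local} gives infinitely many embeddings in this class with distinct finite values of $h_2$. They are pairwise non-isotopic by Lemma \ref{lem:h}(1), and non-loose by Theorem \ref{thm:facts}(4).

In the case of $S^{2n+1}$, choose a point $p$ not on $f(\Lambda)$. The complement of $p$ is contactomorphic to standard $\R^{2n+1}$, where we apply what has just been proved. The track of a Legendrian isotopy has dimension $n{+}1<2n{+}1$, so it can be pushed off $p$. Hence our Legendrians remain pairwise non-isotopic in the sphere.

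Suppose that one of them had a loose chart in the sphere. After shrinking the chart slightly, there is a point $p'$ outside both the chart and the Legendrian. The complement of the Legendrian is connected, so a contact isotopy supported in it moves $p'$ to $p$. This carries the chart into $\R^{2n+1}$, which is a contradiction.
\end{proof}

\section{Further properties of non-loose Legendrians}\label{sec:further}

We end with some consequences of Theorem \ref{thm:main} and two problems which it leaves open.

\begin{proof}[Proof of Corollary \ref{cor:which}]
The contact distribution of $\R^{2n+1}$ is a trivial complex bundle, so the condition is necessary. If it holds, then Theorem \ref{thm:gromov}(2) and general position give a Legendrian embedding of $\Lambda$, to which we apply Theorem \ref{thm:main}.
\end{proof}

\begin{Example}[The Wu manifold]\label{ex:wu}
Let $\Lambda=SU(3)/SO(3)$. The bundle $(T\Lambda\oplus\R)\otimes\C$ is associated to the representation $\operatorname{Sym}^2\C^3$ of $SO(3)$. This representation extends to $SU(3)$, so the bundle is trivial, and by \eqref{eq:stable} so is $T\Lambda\otimes\C$. Thus $\Lambda$ has Legendrian embeddings in $\R^{11}$, and each of their formal classes contains infinitely many non-loose ones. Since $w_2w_3(\Lambda)\neq0$, the manifold $\Lambda$ does not bound, and none of these Legendrians has a Lagrangian filling. They are therefore beyond the reach of the results of \cite{EGL,La} quoted in the introduction.
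\end{Example}

The number $h_2$ is at most four times the number of Reeb chords, so Theorem \ref{thm:local} also gives the following.

\begin{Corollary}\label{cor:chords}
For every $k$, each formal class of a closed connected manifold in $Y$ contains a Legendrian such that every generic Legendrian isotopic to it has at least $k$ Reeb chords. \qed
\end{Corollary}

Taking direct sums of representations shows that $\Omega^r_n(Y;\xi)$ is the whole bordism group for every even $r$. For odd $r$ our argument gives no information about the non-zero classes.

\begin{Question}
What is the subgroup $\Omega^1_n(Y;\xi)$? For example, does some Legendrian embedding of the Wu manifold in $\R^{11}$ have an augmentation?
\end{Question}

Section \ref{sec:surgery} applies in every contact manifold of dimension at least five, and Lemma \ref{lem:twocopy} needs only the Reeb flow. The restriction to contactisations enters through Theorem \ref{thm:facts} and through our use of finitely many Reeb chords.

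\begin{Problem}\label{prob:closed}
Decide whether every formal Legendrian class in every closed contact manifold of dimension at least five contains a non-loose Legendrian.
\end{Problem}

\end{document}
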